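\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sphere}{\mathcal{S}}
\newcommand{\tr}[2]{\lfloor #1\rfloor_{#2}}
\DeclareMathOperator{\dimH}{dim_H}
\DeclareMathOperator{\dimP}{dim_P}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\title{Sharp Packing Dimension Bounds for Pinned Distance Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A planar analytic set of Hausdorff dimension $s\leq 1$ is expected to contain points whose pinned distance sets have dimension arbitrarily close to $s$. The best known lower bound is $3s/4$. We prove the expected bound for the packing dimension of pinned distance sets whenever $s\leq 0.95$. This bound is optimal, and no regularity of the set is assumed. For sets of Hausdorff dimension at least one we obtain the bound $0.97$, improving the bound $0.9356\ldots$ of Fiedler and Stull. Both results follow, by the point-to-set principle, from a lower bound on the Kolmogorov complexity of the distance between two independent points that acquire their information at the same scales.
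\end{abstract}

\maketitle

\section{Introduction}

The point-to-set principle of J.~Lutz and N.~Lutz~\cite{LL} turns lower bounds on the Kolmogorov complexity of individual points into lower bounds on the dimension of sets. One of its main testing grounds has been Falconer's distance problem~\cite{Fal}. For $E\subseteq\R^2$ and $y\in\R^2$, the \emph{pinned distance set} is $\Delta_yE=\{|x-y|\mid x\in E\}$. The pinned form of the problem asks whether every nonempty analytic set $E\subseteq\R^2$ satisfies
\begin{equation}\label{eq:conj}
    \sup_{y\in E}\dim(\Delta_yE)\geq\min\{\dimH E,1\}.
\end{equation}
Self-similar sets show that the right-hand side cannot be increased. The dimension on the left may be taken to be Hausdorff dimension or, in a weaker version, packing dimension. To our knowledge, neither version has been proved for general sets of any given Hausdorff dimension in $(0,1]$.

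Inequality~\eqref{eq:conj} holds when $\dimH E>5/4$, by work of Guth, Iosevich, Ou and Wang~\cite{GIOW}. It also holds when the Hausdorff and packing dimensions of $E$ agree~\cite{Shm,SW,FS24}. The unpinned conjecture for $\dimH E>1$ was recently settled by OpenAI~\cite{OAI} (see also~\cite{ILLLR,BIY}), but that theorem does not provide a pin. For general sets with $s=\dimH E\leq 1$, the best pinned bound is $3s/4$, due to Cholak, Cs\"ornyei, N.~Lutz, P.~Lutz, Mayordomo and Stull~\cite{CCLLMS}. It holds for Hausdorff dimension, and we know of no better bound for packing dimension. For sets of dimension just above one, the record for Hausdorff dimension is $0.7813\ldots$, due to Iosevich and Yavicoli~\cite{IY}. For packing dimension, Keleti and Shmerkin~\cite{KS} obtained $0.9330\ldots$, which Fiedler and Stull~\cite{FS23} raised to $0.9356\ldots$.

Our main result, Theorem~\ref{thm:main}, proves the packing version of~\eqref{eq:conj} over most of the range below one. Every nonempty analytic set $E\subseteq\R^2$ satisfies
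\begin{equation}\label{eq:intro}
    \sup_{y\in E}\dimP(\Delta_yE)\geq\dimH E\qquad\text{whenever }\dimH E\leq 0.95.
\end{equation}
In general, with $s=\min\{\dimH E,1\}$, we obtain the lower bound
\[G(s)=\min\{s,\ 0.57+0.4s\},\]
which equals $0.97$ at $s=1$. The underlying statement about points is Theorem~\ref{thm:effective}. Suppose that $x$ and $y$ are independent, that they and the direction between them have dimension at least $s$, and that their complexities $K_r(x)$ and $K_r(y)$ nearly agree at all precisions $r\leq R$. Then, for any fixed $\varepsilon>0$,
\[K^y_r(|x-y|)\geq (G(s)-\varepsilon)r\]
at some precision $r$ comparable to $R$.

Here is the idea of the proof. Write $h(r)=K_r(x)$ and $D(r)=K^y_r(|x-y|)$. Between precisions $a$ and $2a$, a circle about $y$ cannot be told apart from a line, so projection theorems control the growth of $D$. The usual approach is to cut the range of precisions into intervals of this kind. The cuts lose information: if $x$ acquires many bits early and then none for a long time, the lower bound for $D$ stalls and falls below $sr$. Estimating the size of these losses cannot by itself give a sharp result.

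We show that the losses are paid back. When $s<1$, the Furstenberg set estimate of Ren and Wang~\cite{RW} makes $D$ grow at rate $(s+t)/2>s$ while $h$ grows at a rate $t\in(s,2-s]$. Every stall of $h$ must be preceded by a period of fast growth. The difficulty is that $D$ never grows at a rate above one, so repayment is slow when $s$ is large. We deal with this in two steps. First, when $y$ acquires its information at the same scales as $x$, we prove that the rate $(s+t)/2$ survives on the longer intervals $[a,3a]$, where the circle is visibly curved (Lemma~\ref{lem:twostep}). Second, we pass to a limiting counterexample and a precision at which the fraction $D/h$ is as large as possible. Following $h$ through one rise and one stall then produces a still larger fraction (Lemma~\ref{lem:comb}).

Several ingredients have precedents. Optimizing over Lipschitz functions of the scale goes back to Keleti and Shmerkin~\cite{KS}, and in the algorithmic setting to Stull~\cite{Stull}. Nonlinear intervals are treated by arguments with perpendicular bisectors in~\cite{Stull,FS23,FS24,IY}. Cs\"ornyei and Stull~\cite{CS} have used incidence bounds of Ren--Wang type as complexity inequalities. Fiedler and Stull~\cite{FS23} compare the pin with the other point by choosing a pin of nearly minimal effective packing dimension. Iosevich and Yavicoli~\cite{IY} select two points with matching complexities to bound lower box dimension, in a spirit similar to the surrogate points of~\cite{CCLLMS}.

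We do not prove the Hausdorff version of~\eqref{eq:conj}, and our packing bound falls short of~\eqref{eq:conj} when $\dimH E>0.95$. Proposition~\ref{prop:barrier} shows that reaching dimension one would require progress on a separated form of Erd\H{o}s's pinned distance problem.

\section{Preliminaries}

\subsection{Kolmogorov Complexity of Strings and Points}

We write $K^A(\sigma\mid\tau)$ for the prefix complexity of a string $\sigma$ given a string $\tau$, relative to an oracle $A\subseteq\N$; see~\cite{LV}. Logarithms are to base two. For strings of length $O(R)$, \emph{symmetry of information} states that
\begin{equation}\label{eq:soi}
    K^A(\tau,\tau'\mid\sigma)=K^A(\tau\mid\sigma)+K^A(\tau'\mid\tau,\sigma)+O(\log R),
\end{equation}
with a constant independent of $A$. We also use two counting facts. Fewer than $2^{k+1}$ strings have complexity at most $k$. If a finite set $S$ can be enumerated from $\sigma$, then each $\tau\in S$ has $K(\tau\mid\sigma)\leq\log|S|+O(\log\log(4|S|))$.

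For $x\in\R^n$, let $\tr{x}{r}$ be the point obtained by rounding each coordinate down to a multiple of $2^{-r}$, and put $K^A_r(x)=K^A(\tr{x}{r})$. This agrees with the other usual definitions up to $O(\log r)$~\cite{LS}. For $r\leq r'\leq R$,
\begin{equation}\label{eq:lip}
    -O(\log R)\leq K^A_{r'}(x)-K^A_r(x)\leq n(r'-r)+O(\log R).
\end{equation}
A point $y$ in a superscript stands for an oracle that provides every $\tr{y}{r}$. Directions $e\in\Sphere^1$ are treated as points of $\R^2$, and $e^\perp$ is the rotation of $e$ by a right angle.

\subsection{Asymptotic Conventions}\label{ssec:asymp}

Most of Sections~\ref{sec:proj} and~\ref{sec:dist} takes place along a sequence $R\to\infty$. The oracle, points, strings and precisions may all depend on $R$, while the exponents $s$ and $t$ are fixed. Points stay in a fixed bounded set, precisions are at most $R$, and strings have length $O(R)$. The background oracle is omitted from the notation.

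We write $\alpha\gtrsim\beta$ for $\alpha\geq\beta-o(R)$, and $\alpha\approx\beta$ for $\alpha=\beta+o(R)$. When such a relation is asserted for a range of precisions, the error is uniform over that range. This is the same as asserting it for every choice of precision as a function of $R$. In proving such a relation we may pass to subsequences.

We say that $\sigma$ \emph{determines} $\tau$ if $K(\tau\mid\sigma)\approx0$. For instance, if $\sigma$ allows us to compute a point $z$ up to an error $O(2^{-r})$, then $\sigma$ determines $\tr{z}{r}$. We use~\eqref{eq:soi} without further comment.

\subsection{Packing Dimension and Frostman Measures}

The point-to-set principle for packing dimension~\cite{LL} states that, for every $E\subseteq\R^n$,
\begin{equation}\label{eq:psp}
    \dimP E=\min_{B\subseteq\N}\ \sup_{x\in E}\ \limsup_{r\to\infty}\frac{K^B_r(x)}{r}.
\end{equation}
An oracle attaining the minimum is a \emph{packing oracle} for $E$.

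An \emph{$s$-Frostman measure} is a compactly supported Borel probability measure that gives mass $O(\delta^s)$ to every ball of radius $\delta$. If $E$ is analytic and $0<s<\dimH E$, then $E$ contains the support of an $s$-Frostman measure~\cite{Mat}.

\subsection{Incidences and Radial Projections}

We need two results from geometric measure theory. Let $\delta=2^{-n}$. A nonempty set $S$ of points of the $\delta$-grid in $[-1,1)$ or $[0,1)^2$ is a \emph{$(\delta,t,C)$-set} if, for every $0\leq j\leq n$, each dyadic cube of side $2^{-j}$ contains at most $C2^{-tj}|S|$ points of $S$. For $m\in\delta\Z\cap[-1,1)$ and $c\in\delta\Z$, the \emph{dyadic $\delta$-tube} with slope $m$ and intercept $c$ is the union of all lines with slope in $[m,m+\delta)$ and intercept in $[c,c+\delta)$. The following is~\cite[Theorem~4.1]{RW}; see also~\cite[Theorem~1.1]{OS}.

\begin{theorem}[Ren and Wang]\label{thm:RW}
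    Let $s\in(0,1]$, $t\in(0,2]$ and $\gamma<\min\{t,(s+t)/2,1\}$. There is $\varepsilon>0$ such that the following holds for all small $\delta=2^{-n}$. Let $\mathcal P\subseteq[0,1)^2$ be a $(\delta,t,\delta^{-\varepsilon})$-set and $\mathcal T$ a set of dyadic $\delta$-tubes. Suppose that each point of $\mathcal P$ lies in $M$ tubes of $\mathcal T$ whose slopes are distinct and form a $(\delta,s,\delta^{-\varepsilon})$-set. Then $|\mathcal T|\geq M\delta^{-\gamma}$.
\end{theorem}

The second result is the thin tubes theorem of~\cite[Section~2]{OSW}. It is stated there for measures under which all sufficiently narrow strips have small mass. By compactness, this holds for measures that vanish on lines.

\begin{theorem}[Orponen, Shmerkin and Wang]\label{thm:OSW}
    Let $0<s'<s\leq1$ and $\varepsilon>0$. Let $\mu$ and $\nu$ be $s$-Frostman measures on $\R^2$ that have disjoint supports and vanish on every line. There are a constant $C$ and a Borel set $\Gamma$ with $(\mu\times\nu)(\Gamma)\geq1-\varepsilon$ such that
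    \[\nu\{y\in T\mid (x,y)\in\Gamma\}\leq C\delta^{s'}\]
    for every $x$, every $\delta>0$, and every strip $T$ of width $\delta$ containing $x$.
\end{theorem}

\section{Combinatorial Lemma}\label{sec:comb}

This section concerns two real functions $h$ and $D$, which will later be limits of the complexities of a point and of a distance. Fix $s\in(0,1]$. For $a<b$, let
\[\Lambda_t(a,b)=\max_{a\leq c\leq b}\big(h(a)+t(c-a)-h(c)\big),\]
the amount by which $h$ falls short of growing at rate $t$ from $a$. A pair $(h,D)$ of functions on $[0,1]$ or on $[0,\infty)$ is \emph{admissible} if both functions are nondecreasing, $2$-Lipschitz and zero at $0$, if $h(r)\geq sr$ for all $r$, and if
\begin{equation}\label{eq:adm}
    D(b)-D(a)\geq\frac{s+t}{2}(b-a)-\Lambda_t(a,b)
\end{equation}
for all $t\in[s,2-s]$ and all $a,b$ in the domain with $0<a<b\leq3a$.

\begin{lemma}\label{lem:comb}
    If $(h,D)$ is admissible on $[0,1]$, then $\sup_{0<r\leq1}D(r)/r\geq G(s)$.
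\end{lemma}

\begin{proof}
    Suppose instead that $D(r)\leq ur$ for all $r$, where $u<G(s)$.

    \medskip\noindent\emph{An extremal pair.}
    Consider all admissible pairs on $[0,\infty)$ that satisfy $D(r)\leq ur$. This family is compact under locally uniform convergence. It is invariant under the rescalings that replace $h(r)$ and $D(r)$ by $h(cr)/c$ and $D(cr)/c$. It is nonempty, as we see by rescaling the given pair with $c\to0$. Choose a member that maximizes $D(1)/h(1)$ and, subject to that, minimizes $h(1)$. From now on $(h,D)$ is this pair. Put
    \[f(r)=h(r)-sr,\qquad g(r)=sr-D(r),\qquad W=f+g=h-D,\qquad\theta=\frac{W(1)}{h(1)}>0.\]
    By rescaling and the choice of the pair,
    \begin{equation}\label{eq:extremal}
        W(r)\geq\theta h(r)\text{ for all }r>0,\text{ and equality implies }f(r)/r\geq f(1).
    \end{equation}
    We also set
    \[p=1-s,\qquad q=1+p,\qquad\lambda=s-G(s)\geq0,\qquad g_1=g(1)\in(0,s].\]
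    Then $f\geq0$, the slope of $f$ is at most $q$, and $g(r)\geq(s-u)r>\lambda r$ for $r>0$. With $t=s+\beta$, condition~\eqref{eq:adm} says that
    \begin{equation}\label{eq:adm2}
        g(b)\leq g(a)-\frac\beta2(b-a)+\max_{a\leq c\leq b}\big(f(a)+\beta(c-a)-f(c)\big)
    \end{equation}
    for $0\leq\beta\leq2p$ and $0<a\leq b\leq3a$.

    \begin{claim}
        Let $0<a\leq b\leq3a$.
        \begin{enumerate}
            \item[(i)] If $f\geq f(b)$ on $[a,b]$, then $W(b)\leq W(a)$.
            \item[(ii)] If $f\geq f(a)$ on $[a,b]$, then $g(b)\leq g(a)-\frac pq(f(b)-f(a))$.
            \item[(iii)] If $0\leq\beta\leq2p$ and $f(c)\geq f(a)+\beta(c-a)$ on $[a,3a]$, then $g(a)>(\beta+3\lambda)a$.
        \end{enumerate}
    \end{claim}
    \begin{proof}
        Part (i) is~\eqref{eq:adm2} with $\beta=0$. In (iii), \eqref{eq:adm2} gives $3\lambda a<g(3a)\leq g(a)-\beta a$.

        For (ii), fix $N$ and let $\beta_i=iq/N$. Let $c_0=a$, and for $1\leq i\leq N$ let $c_i$ be the largest minimizer of $f(c)-\beta_ic$ on $[a,b]$. Then $c_0\leq c_1\leq\dots\leq c_N=b$. On $[c_i,c_{i+1}]$ we have $f(c)\geq f(c_i)+\beta_i(c-c_i)$. Since $p/q\leq1/2$ and $\beta_i\leq q$, \eqref{eq:adm2} gives
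        \[g(c_i)-g(c_{i+1})\geq\min\{\beta_i/2,p\}(c_{i+1}-c_i)\geq\frac pq\beta_i(c_{i+1}-c_i).\]
        The choice of $c_{i+1}$ gives $f(c_{i+1})-f(c_i)\leq\beta_{i+1}(c_{i+1}-c_i)$. Sum over $i$ and let $N\to\infty$.
    \end{proof}

    \noindent\emph{One rise and one stall.}
    Call $a>0$ \emph{stable} if $f\geq f(a)$ on $[a,3a]$. The stable points form a closed subset of $(0,\infty)$. The point $1$ is stable. Otherwise a minimizer $r$ of $f$ on $[1,3]$ has $f(r)<f(1)$, and (i) gives $W(r)\leq W(1)\leq\theta h(r)$, which contradicts~\eqref{eq:extremal}.

    Let $b$ be the first stable point $b\geq1$ such that $(b,3b]$ contains no stable point, with $b=\infty$ if there is none. (Two such points have ratio greater than $3$, so there is a first one if there is any.) Each stable $a\in[1,b]$ can be reached from $1$ by a finite increasing chain of stable points with consecutive ratios at most $3$. Indeed, from a stable point $c<a$ move to the last stable point in $(c,\min\{3c,a\}]$; any two consecutive moves either reach $a$ or more than triple $c$. Applying (ii) along the chain gives
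    \begin{equation}\label{eq:rise}
        f(a)\geq f(1)\quad\text{and}\quad g(a)\leq g_1-\frac pq(f(a)-f(1))\qquad\text{for all stable }a\in[1,b].
    \end{equation}
    If $b$ were infinite, the stable points would be unbounded, and~\eqref{eq:rise} would contradict $g(r)\geq(s-u)r$. So $b$ is finite. Let $H=(f(b)-f(1))/q\geq0$. Since $q-p=1$, \eqref{eq:rise} gives $W(b)\leq W(1)+H$.

    \begin{claim}
        We have
        \begin{equation}\label{eq:cycle}
            g_1\Big(3b-1+\frac qsH\Big)\leq H.
        \end{equation}
    \end{claim}
    \begin{proof}
        Take $c\in(b,3b)$ and let $c'$ minimize $f$ on $[c,3c]$. If $c'\geq3b$, put $c''=c'$. Otherwise $c'$ is not stable, and we let $c''$ minimize $f$ on $[c',3c']$. In that case $f(c'')<f(c')$, so $c''>3c$. In both cases $c''\geq3b$, and (i) gives $W(c'')\leq W(c)$. By~\eqref{eq:extremal},
        \[\theta h(3b)\leq\theta h(c'')\leq W(c'')\leq W(c).\]
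        Letting $c\to b$ gives $\theta h(3b)\leq W(b)\leq\theta h(1)+H$. Since $b$ is stable, $h(3b)-h(1)\geq s(3b-1)+qH$. Finally $\theta=(f(1)+g_1)/(f(1)+s)\geq g_1/s$.
    \end{proof}

    \noindent\emph{The size of the rise.}
    Inequality~\eqref{eq:cycle} says that the rise $H$ is large. We now use (iii) to limit it. Define
    \[H_0=\max\Big\{0,\frac{g_1+p}{3(p+\lambda)}-1\Big\},\qquad a_0=1+H_0,\qquad\beta=\frac{g_1-pH_0}{a_0}-3\lambda,\]
    noting that $p+\lambda=1-G(s)>0$. If $H_0>0$, then $\beta=2p$. If $H_0=0$, then $\beta=g_1-3\lambda\leq2p$, and $\beta>0$ by (iii) applied at the stable point $1$ with slope zero. In both cases $0\leq\beta\leq\min\{2p,g_1\}$. Put
    \[H_1=H_0+\frac{2\beta a_0}{q},\qquad m=3+\frac qs.\]

    \begin{claim}
        We have
        \begin{equation}\label{eq:final}
            g_1(2+mH_1)\leq H_1.
        \end{equation}
    \end{claim}
    \begin{proof}
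        It suffices to find $H'\in[0,H_1]$ with $g_1(2+mH')\leq H'$. That inequality forces $g_1m<1$, so it persists when $H'$ is increased. If $H\leq H_0$, we can take $H'=H$, by~\eqref{eq:cycle} and $b\geq1+H$.

        Suppose that $H>H_0$. Let $a_1$ be the last point of $[1,b]$ at which $f=f(1)+qH_0$. Then $a_1\geq a_0$, and $f\geq f(a_1)$ on $[a_1,b]$. Let $a$ minimize $f(c)-\beta c$ on $[a_1,b]$, and put $k=a-a_0\geq0$. Then
        \[0\leq f(a)-f(a_1)\leq\beta k.\]
        We have $f(c)\geq f(a)+\beta(c-a)$ on $[a,b]$ and $f\geq f(b)$ on $[b,3b]$, so $a$ is stable. By~\eqref{eq:rise},
        \[g(a)\leq g_1-pH_0=(\beta+3\lambda)a_0\leq(\beta+3\lambda)a.\]
        By (iii), some $c\in[a,3a]$ has $f(c)<f(a)+\beta(c-a)$. This $c$ lies in $(b,3b]$, so $f(b)\leq f(c)<f(a)+2\beta a$. Thus $L=(f(b)-f(a))/q$ satisfies
        \[0\leq L\leq\frac{2\beta(a_0+k)}{q},\qquad b\geq a+L,\qquad H_0+L\leq H\leq H_0+L+\frac{\beta k}{q}.\]
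        Let $H'=H_0+\min\{L,2\beta a_0/q\}\leq H_1$. Then $b\geq1+H'+k$ and
        \[H'\leq H\leq H'+\frac{3\beta k}{q}\leq H'+3g_1k.\]
        Substituting these into~\eqref{eq:cycle} gives $g_1(2+mH'+3k)\leq H'+3g_1k$, as required.
    \end{proof}

    \noindent\emph{The contradiction.}
    By~\eqref{eq:final}, $H_1>2g_1$. If $H_0=0$, then $H_1=2\beta/q\leq2g_1$, which is impossible. So $H_0>0$ and $\beta=2p$. Then $1+H_1=a_0(1+5p)/q$ and $g_1+p=3(p+\lambda)a_0$, and therefore
    \[g_1=(\alpha-p)+\alpha H_1,\qquad\text{where }\alpha=\frac{3(p+\lambda)(1+p)}{1+5p}\geq p.\]
    By Cauchy--Schwarz, $g_1(mH_1+2)\geq H_1\big(\sqrt{m(\alpha-p)}+\sqrt{2\alpha}\big)^2$. Hence~\eqref{eq:final} implies
    \begin{equation}\label{eq:numeric}
        \sqrt{m(\alpha-p)}+\sqrt{2\alpha}\leq1.
    \end{equation}

    If $s\leq0.95$, then $\lambda=0$ and $p\geq1/20$. Here $m=(4-2p)/s$ and $\alpha-p=2ps/(1+5p)$, so the square of the left-hand side of~\eqref{eq:numeric} is
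    \[\frac{p}{1+5p}\Big(\sqrt{8-4p}+\sqrt{6+6p}\Big)^2\geq\frac{14+2\sqrt{48}}{25}>1.\]
    If $s>0.95$, then $p+\lambda=0.03+0.4p$ and $0\leq p<0.05$. Here $m\geq4$, and $\alpha\geq0.09+0.7p$ because $(1+5p)(\alpha-0.09-0.7p)=0.14p-2.3p^2\geq0$. So the left-hand side of~\eqref{eq:numeric} is at least
    \[2\sqrt{0.09-0.3p}+\sqrt{0.18+1.4p}.\]
    This is concave in $p$ and exceeds $1.02$ at both $p=0$ and $p=0.05$. In each case~\eqref{eq:numeric} fails.
\end{proof}

\section{Kolmogorov Complexity Bound for Orthogonal Projections}\label{sec:proj}

We translate Theorem~\ref{thm:RW} into an inequality for complexities, using the conventions of Section~\ref{ssec:asymp}. The translation is a standard enumeration argument followed by a decomposition into intervals of scales of the kind used in~\cite{SW,OS}. The feature we need is that a shortfall of $\Lambda$ bits in the hypothesis costs at most $\Lambda$ bits in the conclusion.

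\begin{theorem}\label{thm:proj}
    Fix $s\in(0,1]$ and $t\in[s,2-s]$. Let $z\in\R^2$, $e\in\Sphere^1$, $n\leq R$ and $\Lambda\gtrsim0$, and let $\sigma$ be a string. Suppose that, for all $j\leq n$,
    \begin{equation}\label{eq:projhyp}
        K(\tr{z}{j}\mid\sigma)\gtrsim tj-\Lambda\qquad\text{and}\qquad K(\tr{e}{j}\mid\tr{z}{n},\sigma)\gtrsim sj.
    \end{equation}
    Then
    \[K(\tr{z}{n}\mid\tr{e}{n},\tr{e\cdot z}{n},\sigma)\lesssim K(\tr{z}{n}\mid\sigma)-\frac{s+t}{2}n+\Lambda.\]
\end{theorem}

\begin{proof}
    All complexities in this proof are conditional on $\sigma$. Write $\ell=(\tr{e}{n},\tr{e\cdot z}{n})$ and $\gamma(t)=\min\{t,(s+t)/2,1\}$.

    \begin{claim}
        For any fixed $t\in[0,2]$, if~\eqref{eq:projhyp} holds with $\Lambda=0$, then $K(\tr{z}{n}\mid\ell)\lesssim K(\tr{z}{n})-\gamma(t)n$.
    \end{claim}
    \begin{proof}
        This is trivial if $t=0$ or $n=o(R)$. We may therefore assume that $t>0$ and that $n/R$ is bounded below, so all errors are $o(n)$. After possibly exchanging the coordinates and applying a fixed rational affine map, we may assume that $z\in[0,1)^2$ and that the line $\{z'\mid e\cdot z'=e\cdot z\}$ has slope in $[-1/2,1/2]$. Let $m_0$ be this slope rounded to precision $n$, and let $P_0=\tr{z}{n}$ and $\delta=2^{-n}$.

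        For $\delta$-grid points $P\in[0,1)^2$ and $m\in[-1,1)$, let $T(P,m)$ be the dyadic $\delta$-tube containing the line through $P$ with slope $m$. The tube $T_0=T(P_0,m_0)$ and the string $\ell$ determine each other. Put
        \[k_1=K(P_0),\qquad k_2=K(m_0\mid P_0),\qquad k_3=K(T_0).\]
        By~\eqref{eq:projhyp}, there is an integer $k_0=o(n)$ such that $(P,m)=(P_0,m_0)$ satisfies
        \begin{align}
            K(P\mid\tr{P}{j})&\leq k_1-tj+k_0\quad\text{for all }j\leq n,\label{eq:P}\\
            K(m\mid\tr{m}{j},P)&\leq k_2-sj+k_0\quad\text{for all }j\leq n,\qquad K(T(P,m))\leq k_3.\label{eq:m}
        \end{align}
        We may round $s$ and $t$ to multiples of $1/n$ in these conditions. Their solutions can then be enumerated from $\sigma$ and $O(\log n)$ further bits.

        Let $\Theta(P)$ be the set of slopes $m$ satisfying~\eqref{eq:m}. Since $m_0\in\Theta(P_0)$, there is a power of two $M\leq|\Theta(P_0)|$ with $\log M\gtrsim k_2$. Let $\mathcal P$ be the set of points $P$ that satisfy~\eqref{eq:P} and have $|\Theta(P)|\geq M$. This set can be enumerated in the same way and contains $P_0$, so $\log|\mathcal P|\gtrsim k_1$.

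        By~\eqref{eq:P}, a dyadic square of side $2^{-j}$ contains $O(2^{k_1-tj+k_0})$ points of $\mathcal P$. So $\mathcal P$ is a $(\delta,t,\delta^{-o(1)})$-set. Likewise, by~\eqref{eq:m}, any $M$ elements of $\Theta(P)$ form a $(\delta,s,\delta^{-o(1)})$-set. There are fewer than $2^{k_3+1}$ tubes $T(P,m)$ with $m\in\Theta(P)$, so Theorem~\ref{thm:RW} gives $k_3\gtrsim k_2+\gamma(t)n$. The pairs $(P_0,T_0)$ and $(P_0,m_0)$ determine each other, and therefore
        \[K(P_0\mid T_0)\approx k_1+k_2-k_3\lesssim k_1-\gamma(t)n.\qedhere\]
    \end{proof}

    For the general case, write $\kappa(j)=K(\tr{z}{j})$, fix $N$, and let $t_i=it/N$. Let $j_0=0$ and $j_{N+1}=n$. For $1\leq i\leq N$, let $j_i$ be the largest minimizer of $\kappa(j)-t_ij$ over $0\leq j\leq n$. These integers are nondecreasing in $i$; put $n_i=j_{i+1}-j_i$.

    For $j\geq j_i$ we have $\kappa(j)-\kappa(j_i)\gtrsim t_i(j-j_i)$. So the claim applies to the point $2^{j_i}(z-\tr{z}{j_i})$, with exponent $t_i$, precision $n_i$, and $\tr{z}{j_i}$ added to $\sigma$. It gives
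    \[K(\tr{z}{j_{i+1}}\mid\tr{z}{j_i},\ell)\lesssim\kappa(j_{i+1})-\kappa(j_i)-\gamma(t_i)n_i.\]
    Summing over $0\leq i\leq N$ yields $K(\tr{z}{n}\mid\ell)\lesssim\kappa(n)-\sum_i\gamma(t_i)n_i$. Now $\gamma(t_i)\geq\gamma(t)-(t-t_i)$. For $i<N$, the choice of $j_{i+1}$ gives $t_{i+1}n_i\geq\kappa(j_{i+1})-\kappa(j_i)$. Hence
    \begin{align*}
        \sum_{i\leq N}\gamma(t_i)n_i&\geq\gamma(t)n-tj_N+\sum_{i<N}t_in_i\\
        &\gtrsim\gamma(t)n-tj_N+\kappa(j_N)-\frac{2n}{N}\\
        &\gtrsim\gamma(t)n-\Lambda-\frac{2n}{N}.\tag{by~\eqref{eq:projhyp}}
    \end{align*}
    Since $N$ is arbitrary and $\gamma(t)=(s+t)/2$, the theorem follows.
\end{proof}

\section{Kolmogorov Complexity Bound for Distances}\label{sec:dist}

\begin{theorem}\label{thm:effective}
    For every $s\in(0,1]$ and $u<G(s)$ there is $\eta>0$ with the following property. Let $A\subseteq\N$, let $x,y\in\R^2$ be distinct, let $e=(x-y)/|x-y|$, and let $R$ be sufficiently large in terms of these data. Suppose that the following hold for all $r\leq R$.
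    \begin{description}
        \item[\textup{(C1)}] $K^A_r(x)\geq sr-\eta R$.
        \item[\textup{(C2)}] $K^{A,x}_r(e)\geq sr-\eta R$ and $K^{A,y}_r(e)\geq sr-\eta R$.
        \item[\textup{(C3)}] $K^{A,y}_R(x)\geq K^A_R(x)-\eta R$.
        \item[\textup{(C4)}] $|K^A_r(x)-K^A_r(y)|\leq\eta R$.
    \end{description}
    Then $K^{A,y}_r(|x-y|)\geq ur$ for some $r\in[\eta R,R]$.
\end{theorem}

The proof occupies the rest of this section. Suppose that the theorem fails for some $s$ and $u$. For each $\eta=1/k$ there are then $A$, $x$ and $y$ that give counterexamples for arbitrarily large $R$. A similarity with rational coefficients moves $x$ and $y$ to within $1/10$ of $(1,0)$ and $(0,0)$, respectively. For a fixed pair, this changes the complexities above by $O(\log R)$. Choosing one sufficiently large $R$ for each $k$, we obtain a sequence as in Section~\ref{ssec:asymp}, with $x$ and $y$ in these positions. Along it, (C1)--(C4) hold with errors $o(R)$, and $d=|x-y|$ satisfies
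\begin{equation}\label{eq:fail}
    K^y_r(d)\lesssim ur\qquad\text{for all }r\leq R.
\end{equation}
We work along this sequence. Fix $t\in[s,2-s]$ and write $\gamma=(s+t)/2$.

\begin{observation}\label{obs:indep}
    Let $m\leq R$.
    \begin{enumerate}
        \item[(a)] If $\sigma$ and $\tau$ are determined by $(\tr{x}{R},\tr{y}{m})$, then $K^y(\tau\mid\sigma)\approx K(\tau\mid\sigma,\tr{y}{m})$.
        \item[(b)] If $m\leq r\leq R$, then $K(\tr{y}{r}\mid\tr{y}{m},\tr{x}{R})\approx K(\tr{y}{r}\mid\tr{y}{m})$.
    \end{enumerate}
\end{observation}
\begin{proof}
    By (C3), $K^y_R(x)\approx K(\tr{x}{R}\mid\tr{y}{m})\approx K_R(x)$. Expand each of the first two quantities as the complexity of $\sigma$, plus that of $\tau$ given $\sigma$, plus that of $\tr{x}{R}$ given both. Each term relative to $y$ is $\lesssim$ the corresponding term conditional on $\tr{y}{m}$. The sums agree, so the terms agree, which proves (a). Symmetry of information also gives $K(\tr{y}{m}\mid\tr{x}{R})\approx K_m(y)$. Subtracting this from the same relation at precision $r$ proves (b).
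\end{proof}

The first estimate covers the range in which distance is a linear function of $x$.

\begin{lemma}\label{lem:onestep}
    Let $n\leq a$ and $a+n\leq R$. Let $y'$ be either $y$ or $\tr{y}{m}$ with $m\geq n$. Suppose that $K_{a+j}(x)-K_a(x)\gtrsim tj-\Lambda$ for all $0\leq j\leq n$. Then
    \[K^y\big(\tr{|x-y'|}{a+n}\bigm|\tr{x}{a}\big)\gtrsim\gamma n-\Lambda.\]
\end{lemma}
\begin{proof}
    The case $j=0$ shows that $\Lambda\gtrsim0$, so we may assume that $n$ is large. Let $x_0=\tr{x}{a}$, $z=2^a(x-x_0)$ and $\tau=\tr{|x-y'|}{a+n}$. The direction from $y'$ to $x_0$ is $e+O(2^{-n})$, and Taylor's theorem gives
    \[|x-y'|=|x_0-y'|+2^{-a}\,e\cdot z+O(2^{-a-n}).\]
    Thus, relative to $y$, the strings $x_0$ and $\tau$ determine $\ell=(\tr{e}{n},\tr{e\cdot z}{n})$. By the hypothesis and (C2), Theorem~\ref{thm:proj} applies to $z$ and $e$ with $\sigma=x_0$. Therefore
    \begin{align*}
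        K^y(\tau\mid x_0)&\gtrsim K^y(\tr{z}{n}\mid x_0)-K^y(\tr{z}{n}\mid\tau,x_0)\\
        &\gtrsim K(\tr{z}{n}\mid x_0)-K(\tr{z}{n}\mid\ell,x_0)\tag{by Observation~\ref{obs:indep}(a) at precision $0$}\\
        &\gtrsim\gamma n-\Lambda.\qedhere
    \end{align*}
\end{proof}

The next lemma continues past precision $2a$. At that precision, $x$ is confined to a curved rectangle of size $2^{-a}\times2^{-2a}$. Once this rectangle is straightened and rescaled, the distance from $y$ is again a projection. Its direction is given by the digits of $y$ beyond precision $a$, which is where (C4) enters.

\begin{lemma}\label{lem:twostep}
    Let $2a\leq b\leq\min\{3a,R\}$, and suppose that $K_{a+j}(x)-K_a(x)\gtrsim tj$ for all $j\leq b-a$. Then
    \[K^y(\tr{d}{b}\mid\tr{x}{a})\gtrsim\gamma(b-a).\]
\end{lemma}
\begin{proof}
    We may assume that $a$ is large. Let $n=b-2a\leq a$, and put
    \[x_0=\tr{x}{a},\qquad y_0=\tr{y}{a},\qquad d_0=|x_0-y_0|,\qquad e_0=\frac{x_0-y_0}{d_0}=e+O(2^{-a}).\]
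    Write $x-x_0=\xi_1e_0+\xi_2e_0^\perp$ and $y-y_0=\zeta_1e_0+\zeta_2e_0^\perp$. All four coordinates are $O(2^{-a})$. With $\rho=|x-y_0|^2$, we have the identities
    \begin{align}
        \rho&=d_0^2+2d_0\xi_1+\xi_1^2+\xi_2^2,\label{eq:rho}\\
        d^2&=\rho-2\zeta_2\xi_2-2\zeta_1(d_0+\xi_1)+\zeta_1^2+\zeta_2^2.\label{eq:dsq}
    \end{align}
    Define
    \[\sigma=(x_0,y_0,\tr{\rho}{2a}),\qquad z=\big(2^{2a}(\rho-\tr{\rho}{2a}),\ 2^a\xi_2\big),\]
    and let $v$ be the unit vector in the direction of $(1,-2^{a+1}\zeta_2)$. The strings $\sigma$ and $\tr{z}{n}$ are determined by $(\tr{x}{R},y_0)$. We need three further facts.
    \begin{enumerate}
        \item[(F1)] By~\eqref{eq:rho}, $\sigma$ gives $\xi_1$ up to $O(2^{-2a})$. So for $j\leq n$, the pair $(\sigma,\tr{z}{j})$ determines $\tr{x}{a+j}$ and $\tr{\rho}{2a+j}$.
        \item[(F2)] By~\eqref{eq:dsq}, $\rho=d^2+2\zeta_1d_0+O(2^{-2a})$. So relative to $y$, the pair $(x_0,\tr{d}{b})$ determines $\sigma$.
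        \item[(F3)] Relative to $y$, the string $\sigma$ gives $\zeta_1$ and $\zeta_2$, and it gives $\zeta_1\xi_1$ up to $O(2^{-3a})$. By~\eqref{eq:dsq}, $(\sigma,\tr{d}{b})$ then gives $\rho-2\zeta_2\xi_2$ up to $O(2^{-b})$. Since
        \[(1,-2^{a+1}\zeta_2)\cdot z=2^{2a}\big(\rho-2\zeta_2\xi_2-\tr{\rho}{2a}\big),\]
        the pair $(\sigma,\tr{d}{b})$ determines $\ell=(\tr{v}{n},\tr{v\cdot z}{n})$ relative to $y$.
    \end{enumerate}
    Put
    \[\Lambda=K^y(\tr{\rho}{2a}\mid x_0)-\gamma a.\]
    The numbers $\rho$ and $|x-y_0|$ determine each other at every precision, so Lemma~\ref{lem:onestep} gives $\Lambda\gtrsim0$. We check the two hypotheses of Theorem~\ref{thm:proj} for $z$, $v$ and $\sigma$.

    \begin{claim}
        For all $j\leq n$, $K(\tr{z}{j}\mid\sigma)\gtrsim tj-\Lambda$.
    \end{claim}
    \begin{proof}
        Let $\Lambda_j=K_{a+j}(x)-K_a(x)-tj$. For $i\leq a$ we have $j+i\leq b-a$, so the hypothesis of the lemma gives $K_{a+j+i}(x)-K_{a+j}(x)\gtrsim ti-\Lambda_j$. Apply Lemma~\ref{lem:onestep} from precision $a+j$, with length $a$ and $y'=y_0$. It gives
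        \[K^y(\tr{\rho}{2a+j}\mid\tr{x}{a+j})\gtrsim\gamma a-\Lambda_j.\]
        By Observation~\ref{obs:indep}(a), $K^y(\tr{x}{a+j}\mid x_0)\approx tj+\Lambda_j$. Hence
        \begin{align*}
            K(\tr{z}{j}\mid\sigma)&\gtrsim K^y(\tr{z}{j},\sigma\mid x_0)-K^y(\sigma\mid x_0)\\
            &\gtrsim K^y(\tr{x}{a+j},\tr{\rho}{2a+j}\mid x_0)-(\gamma a+\Lambda)\tag{by (F1)}\\
            &\gtrsim(tj+\Lambda_j)+(\gamma a-\Lambda_j)-(\gamma a+\Lambda)=tj-\Lambda.\qedhere
        \end{align*}
    \end{proof}

    \begin{claim}
        For all $j\leq n$, $K(\tr{v}{j}\mid\tr{z}{n},\sigma)\gtrsim sj$.
    \end{claim}
    \begin{proof}
        Let $w=2^a(y-y_0)$. By (C4) and the hypothesis of the lemma, $K(\tr{w}{i}\mid y_0)\gtrsim si$ for $i\leq j$. By (C2), $K(\tr{e^\perp}{i}\mid\tr{w}{j},y_0)\gtrsim K^y_i(e)\gtrsim si$. So Theorem~\ref{thm:proj}, with both exponents equal to $s$, gives
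        \[K(\tr{w}{j}\mid\ell',y_0)\lesssim K(\tr{w}{j}\mid y_0)-sj,\qquad\text{where }\ell'=(\tr{e^\perp}{j},\tr{e^\perp\cdot w}{j}).\]
        We have $2^a\zeta_2=e_0^\perp\cdot w=e^\perp\cdot w+O(2^{-a})$ and $j\leq a$. Thus $(x_0,y_0,\tr{v}{j})$ determines $\ell'$, and
        \begin{align*}
            K(\tr{v}{j}\mid\tr{z}{n},\sigma)&\gtrsim K(\tr{v}{j}\mid\tr{x}{R},y_0)\\
            &\gtrsim K(\tr{w}{j}\mid\tr{x}{R},y_0)-K(\tr{w}{j}\mid\tr{v}{j},\tr{x}{R},y_0)\\
            &\gtrsim K(\tr{w}{j}\mid y_0)-K(\tr{w}{j}\mid\ell',y_0)\tag{by Observation~\ref{obs:indep}(b)}\\
            &\gtrsim sj.\qedhere
        \end{align*}
    \end{proof}

    We can now apply Theorem~\ref{thm:proj}:
    \begin{align*}
        K^y(\tr{d}{b}\mid x_0)&\approx K^y(\sigma\mid x_0)+K^y(\tr{d}{b}\mid\sigma)\tag{by (F2)}\\
        &\gtrsim\gamma a+\Lambda+K^y(\tr{z}{n}\mid\sigma)-K^y(\tr{z}{n}\mid\tr{d}{b},\sigma)\\
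        &\gtrsim\gamma a+\Lambda+K(\tr{z}{n}\mid\sigma)-K(\tr{z}{n}\mid\ell,\sigma)\tag{by Observation~\ref{obs:indep}(a) and (F3)}\\
        &\gtrsim\gamma a+\Lambda+\gamma n-\Lambda.\tag{by Theorem~\ref{thm:proj}}
    \end{align*}
    The last line equals $\gamma(b-a)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:effective}]
    By~\eqref{eq:lip} and the Arzel\`a--Ascoli argument, we may pass to a subsequence along which the limits
    \[h(r)=\lim\frac{K_{\lfloor rR\rfloor}(x)}{R},\qquad D(r)=\lim\frac{K^y_{\lfloor rR\rfloor}(d)}{R}\]
    exist uniformly for $r\in[0,1]$. Both functions are nondecreasing, $2$-Lipschitz and zero at $0$. By (C1), $h(r)\geq sr$. By~\eqref{eq:fail}, $D(r)\leq ur$. We show that~\eqref{eq:adm} holds, which contradicts Lemma~\ref{lem:comb}.

    Relative to $y$, the string $\tr{x}{a}$ determines $\tr{d}{a}$. So for integers $a\leq b\leq R$,
    \[K^y_b(d)-K^y_a(d)\gtrsim K^y(\tr{d}{b}\mid\tr{x}{a}).\]
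    Passing to the limit, Lemma~\ref{lem:onestep} gives~\eqref{eq:adm} whenever $b\leq2a$. Lemma~\ref{lem:twostep} gives it whenever $2a<b\leq3a$ and $\Lambda_t(a,b)=0$.

    Now let $2a<b\leq3a$ be arbitrary. With $\varphi(c)=h(c)-tc$, we have $\Lambda_t(a,b)=\varphi(a)-\min_{[a,b]}\varphi$. Let $a'$ minimize $\varphi$ on $[a,2a]$. Let $b'$ be the largest point of $[2a,b]$ such that $\varphi\geq\varphi(a')$ on $[a',b']$. Each of $[a,a']$, $[a',b']$ and $[b',b]$ is either a single point or an interval of a kind already treated. If $b'<b$, then $\varphi(b')=\varphi(a')$. So the three values of $\Lambda_t$ are
    \[\varphi(a)-\varphi(a'),\qquad0,\qquad\varphi(a')-\min_{[a,b]}\varphi.\]
    They add up to $\Lambda_t(a,b)$, and adding the three inequalities gives~\eqref{eq:adm}.
\end{proof}

\section{Packing Dimension Bounds}

We first show that every Frostman measure that vanishes on lines supplies pairs to which Theorem~\ref{thm:effective} applies. Conditions (C1)--(C3) hold for almost all pairs. Condition (C4) need not, but for packing dimension we only need it at infinitely many $R$, and this follows by pigeonholing.

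\begin{lemma}\label{lem:typical}
    Let $s\in(0,1]$ and $\eta>0$. Let $\mu$ be an $s$-Frostman measure on $\R^2$ that vanishes on every line, and let $A$ be an oracle that computes the $\mu$-measures of the half-open dyadic squares.
    \begin{enumerate}
        \item[(a)] For every oracle $B$ and $\mu$-almost every $x$, we have $K^{A,B}_r(x)\geq K^A_r(x)-O(\log r)$.
        \item[(b)] For $(\mu\times\mu)$-almost every $(x,y)$, conditions \textup{(C1)--(C3)} hold for all large $R$.
        \item[(c)] For $\mu$-almost every $y$, the points $x$ such that \textup{(C4)} holds for infinitely many $R$ form a set of positive $\mu$-measure.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Let $I_r(x)=-\log\mu(Q)$, where $Q$ is the dyadic square of side $2^{-r}$ containing $x$. The coding theorem~\cite{LV} gives $K^A_r(x)\leq I_r(x)+O(\log r)$. By Kraft's inequality,
    \[\mu\{x\mid K^{A,B}_r(x)<I_r(x)-2\log r\}\leq r^{-2}.\]
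    The Borel--Cantelli lemma now gives (a). It also gives (C1) for almost every $x$, since $I_r(x)\geq sr-O(1)$. All our complexities are Borel functions of $(x,y)$, so taking $B$ to encode $y$ and using Fubini's theorem gives (C3) for almost every pair.

    For (C2), apply Theorem~\ref{thm:OSW} to the normalized restrictions $\mu_1$ and $\mu_2$ of $\mu$ to two disjoint closed balls of positive measure. Fix $x$ in the first ball. The points $y$ of the second ball with a given value of $\tr{e}{r}$ lie in a strip of width $O(2^{-r})$ through $x$. Counting short descriptions, we get
    \[\mu_2\{y\mid(x,y)\in\Gamma\text{ and }K^{A,x}_r(e)<s'r-2\log r\}=O(r^{-2}).\]
    Apply Borel--Cantelli, and then let $\varepsilon\to0$ and $s'\to s$. Countably many pairs of balls cover almost all pairs of points, so $\liminf_rK^{A,x}_r(e)/r\geq s$ for almost every $(x,y)$. The same holds with $x$ and $y$ exchanged. This proves (b).

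    For (c), fix an integer $N\geq4/\eta$. Define the \emph{$R$-type} of a point $x$ in the support of $\mu$ to be the list of the numbers $K^A_{\lfloor iR/N\rfloor}(x)$ for $0\leq i\leq N$, each rounded down to a multiple of $R/N$. For large $R$, the number of types is at most a constant $L$ depending only on $N$. By~\eqref{eq:lip}, two points of the same type have complexities within $3R/N+O(\log R)$ of each other at every precision $r\leq R$. They therefore satisfy (C4) when $R$ is large.

    Let $m_R(y)$ be the measure of the set of points with the same $R$-type as $y$. For $\alpha>0$ and large $R$, we have $\mu\{y\mid m_R(y)<\alpha\}\leq L\alpha$. By Fatou's lemma, the set of $y$ with $m_R(y)\to0$ has measure at most $L\alpha$ for every $\alpha$, so it is null. For every other $y$, the points that share the $R$-type of $y$ for infinitely many $R$ have measure at least $\limsup_Rm_R(y)>0$.
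\end{proof}

\begin{theorem}\label{thm:main}
    Let $s\in(0,1]$ and $G(s)=\min\{s,\ 0.57+0.4s\}$. If $\mu$ is an $s$-Frostman measure on $\R^2$ with support $F$, then
    \[\dimP(\Delta_yF)\geq G(s)\qquad\text{for $\mu$-almost every }y.\]
    Consequently, if $E\subseteq\R^2$ is analytic and $\dimH E\geq s$, then
    \[\sup_{y\in E}\dimP(\Delta_yE)\geq G(s).\]
    For $s\leq0.95$ this bound equals $s$ and is optimal.
\end{theorem}
\begin{proof}
    At most countably many lines have positive $\mu$-measure. Each of them meets $F$ in a set of Hausdorff dimension at least $s$, so $\dimH(\Delta_yF)\geq s$ for every $y$ on such a line. If any mass lies off these lines, we restrict $\mu$ to their complement and normalize. We may thus assume that $\mu$ vanishes on every line.

    Fix $u<G(s)$. Take $\eta$ from Theorem~\ref{thm:effective} and $A$ from Lemma~\ref{lem:typical}. Almost every $y$ satisfies the conclusion of Lemma~\ref{lem:typical}(c) and is such that the conclusion of (b) holds for almost every $x$. Fix such a $y$, and let $B$ be a packing oracle for $\Delta_yF$. We can choose $x\in F\setminus\{y\}$ so that (C1)--(C4) hold together for infinitely many $R$ and, by Lemma~\ref{lem:typical}(a),
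    \begin{equation}\label{eq:B}
        K^{A,B,y}_r(x)\geq K^A_r(x)-O(\log r).
    \end{equation}
    Let $d=|x-y|$. Theorem~\ref{thm:effective} gives $K^{A,y}_r(d)\geq ur$ for infinitely many $r$. Up to errors $O(\log r)$,
    \begin{align*}
        K^B_r(d)&\geq K^{A,B,y}_r(x)-K^{A,B,y}(\tr{x}{r}\mid\tr{d}{r})\\
        &\geq K^{A,y}_r(x)-K^{A,y}(\tr{x}{r}\mid\tr{d}{r})\tag{by~\eqref{eq:B}}\\
        &=K^{A,y}_r(d).\tag{by~\eqref{eq:soi}}
    \end{align*}
    By~\eqref{eq:psp}, $\dimP(\Delta_yF)\geq u$. Letting $u\to G(s)$ along a sequence proves the first assertion.

    The second assertion follows by applying the first to $s'$-Frostman measures supported in $E$ and letting $s'\to s$. For optimality, take a self-similar Cantor set $E$ whose Hausdorff and packing dimensions both equal $s$. Each $\Delta_yE$ is a Lipschitz image of $E$, so its packing dimension is at most $s$.
\end{proof}

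We close with the obstacle to extending~\eqref{eq:intro} up to dimension one. A well-distributed set of $N$ points in the unit square is expected to contain a pin with $N^{1-o(1)}$ distances that are $1/N$-separated. The recent pinned theorem of~\cite{OAI2} gives this many distinct distances, but it does not separate them. Falconer's construction~\cite{Fal}, with geometrically spaced precisions, shows that a persistent failure of the separated statement would refute even the packing version of~\eqref{eq:conj}.

\begin{proposition}\label{prop:barrier}
    Let $\kappa\in(0,1)$. Suppose that for every large $k$ there is a set $X_k\subseteq[0,1)^2$, with exactly one point in each dyadic square of side $2^{-k}$, such that for each $y\in X_k$ the set $\Delta_yX_k$ is covered by $2^{(2-2\kappa)k}$ intervals of length $2^{-2k}$. Then some compact $E\subseteq\R^2$ has $\dimH E>1$ and $\sup_{y\in E}\dimP(\Delta_yE)<1$.
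\end{proposition}
\begin{proof}
    Fix a large integer $T$. Let $m_0=0$ and $E_0=[0,1)^2$. For $j\geq1$, let $k_j=T^j$ and $m_j=\lceil(2-\kappa)k_j\rceil$, and let $E_j$ be the union of the dyadic squares of side $2^{-m_j}$ that meet $X_{k_j}\cap E_{j-1}$. Put $E=\bigcap_j\overline{E_j}$.

    The natural measure on $E$ gives mass $O(2^{-H(n)})$ to balls of radius $2^{-n}$, where $H$ has slope $2$ on each $[m_{j-1},k_j]$ and is constant on each $[k_j,m_j]$. Hence
    \[\dimH E\geq\liminf_{j\to\infty}\frac{H(m_j)}{m_j}\geq\frac{2(1-2/T)}{2-\kappa}>1.\]
    Every point of $E$ is within $O(2^{-m_j})$ of $X_{k_j}$. So for $y\in E$, the set $\Delta_yE$ is covered by $O(2^{m_j-\kappa k_j})$ intervals of length $2^{-m_j}$. For $m_j\leq n\leq m_{j+1}\leq2Tk_j$, it is therefore covered by $O(2^{n-\kappa k_j})$ intervals of length $2^{-n}$. Its upper box dimension, and hence its packing dimension, is at most $1-\kappa/(2T)$.
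\end{proof}

\end{document}
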